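\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}

\newcommand{\gam}{\Gamma}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}
\DeclareMathOperator{\Bg}{Big}

\title{Chromatic numbers and subgroups of hierarchically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the right-angled Artin subgroups of any hierarchically hyperbolic group have defining graphs of bounded chromatic number. No colorability hypothesis is needed, because the orthogonality graph of the unbounded domains turns out always to have finite chromatic number. We then construct a compact nonpositively curved square complex whose fundamental group violates every such bound. This gives a cubulated group which does not embed, even virtually, in any hierarchically hyperbolic group.
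\end{abstract}
\maketitle

\section{Introduction}
Let $H$ be a hierarchically hyperbolic group, or \emph{HHG}, in the sense of Behrstock, Hagen and Sisto \cite{BHS2}. Call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. For a finite simplicial graph $\gam$, we write $\chi(\gam)$ for its chromatic number. The \emph{right-angled Artin group} $A(\gam)$ has a generator for each vertex of $\gam$ and a commutation relation for each edge.

Mapping class groups and compact special groups are HHGs, as are many other cubulated groups \cite{BHS1,HS}. Behrstock, Hagen and Sisto asked whether all cubulated groups are \cite[Question A]{BHS2}, and Shepherd showed that the usual construction, by factor systems, can fail \cite{She}. Our subject is the corresponding embedding problem:

\begin{quest}\label{q:main}
Is every cubulated group isomorphic to a subgroup of an HHG?
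\end{quest}

Embedding in an HHG is a much weaker condition than being one. For example, the $(3,3,3)$ triangle group is not an HHG \cite{PS}, but it is a subgroup of the HHG $\mathbb{Z}^3\rtimes S_3$. An obstruction to embedding has to survive arbitrary distortion, and a few such obstructions are known. Subgroups of an HHG satisfy the Tits alternative, have undistorted cyclic subgroups, and have finite asymptotic dimension \cite{DHS1,DHS2,BHS3}. These say nothing about Question \ref{q:main}, since cubulated groups have all three properties \cite{SW,Hgl,Wr}.

We use an obstruction that Kim and Koberda found for mapping class groups \cite{KK}. They showed that if $A(\gam)$ embeds in the mapping class group of a surface, then $\gam$ embeds in the clique graph of the curve graph. The curve graph has finite chromatic number by work of Bestvina, Bromberg and Fujiwara \cite{BBF}, so $\chi(\gam)$ is bounded. Oh and Park recently extended this argument to HHGs satisfying additional algebraic hypotheses \cite{OP}. Their chromatic bound, which covers compact special groups, also uses \emph{colorability}: a finite coloring of the domains that is invariant under a finite index subgroup. Hagen has constructed HHGs with no colorable structure \cite{Hag}. Our main result removes all of these hypotheses.

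\begin{thm}\label{t:hhg}
For every HHG $H$ there is an integer $N$ such that $\chi(\gam)\le N$ whenever $A(\gam)$ embeds in $H$. In particular, there are graphs $\gam$ of arbitrarily large girth for which $A(\gam)$ does not embed in $H$.
\end{thm}

The main step is Theorem \ref{t:orth}, which colors the unbounded domains of any HHG with finitely many colors, though not equivariantly. For cubulated groups the bound fails, and so the answer to Question \ref{q:main} is negative.

\begin{thm}\label{t:cube}
There is a compact, connected, nonpositively curved square complex whose fundamental group $G$ contains $A(\gam)$ for triangle-free graphs $\gam$ of arbitrarily large chromatic number. No finite index subgroup of $G$ embeds in an HHG.
\end{thm}

The failure is always slow, so that no cubulated group contains all two-dimensional right-angled Artin groups.

\begin{thm}\label{t:log}
Let $G$ act properly on a CAT(0) cube complex whose vertices have bounded degree. There is a constant $c$ such that $\chi(\gam)\le c(\log n)^c$ whenever $\gam$ has $n\ge3$ vertices and $A(\gam)$ embeds in $G$. In particular, there are graphs $\gam$ of arbitrarily large girth for which $A(\gam)$ does not embed in $G$.
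\end{thm}

\section{Acknowledgements}
Sending the vertices of $\gam$ to cliques, coloring a clique by its set of colors, and concluding with Erd\H{o}s' theorem are all ideas of Kim and Koberda \cite{KK}. The bounded sets of stopping points in Lemma \ref{l:color} are modeled on the tightness arguments of \cite{BF,BHS3}. The construction in Section \ref{s:cube} starts from complexes of Davies and Petyt \cite{DP}, which follow earlier examples of Chepoi and Hagen \cite{CH}. The linear rule used there is of the kind that defines the bireversible automaton in \cite{BDR}. Aperiodic behavior in compact square complexes goes back to Wise \cite{Wise}, and was applied to factor systems in \cite{She}.

\section{The proof of Theorem \ref{t:hhg}}
Fix an HHG $H$ with a word metric. Each \emph{domain} $U$ of its structure comes with a hyperbolic geodesic space $\C U$ and a projection $\pi_U\colon H\to\C U$. Two distinct domains are related in exactly one of three ways: one is properly nested in the other ($U\pnest V$), they are orthogonal ($U\perp V$), or they are transverse ($U\trans V$). We write $U\nest V$ if $U\pnest V$ or $U=V$. If $U\nest V$ and $V\perp W$ then $U\perp W$. If $U\pnest V$ or $U\trans V$, there is a relative projection $\rho^U_V$ in $\C V$.

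We replace each of the bounded sets $\pi_U(x)$ and $\rho^U_V$ by one of its points. We write $d_U$ for the metric on $\C U$, and omit $\pi_U$ from its arguments. There is an integer $E\ge1$ for which the following standard facts hold. Those given without a reference follow directly from the definitions in \cite[\S1]{BHS2}; see \cite[\S2.1]{DHS2} for (10).
\begin{enumerate}[(1)]
\item Each $\pi_U$ is $E$-Lipschitz, and Gromov products in $\C U$ satisfy $(a|c)_o\ge\min\{(a|b)_o,(b|c)_o\}-E$.
\item A set of domains with no transverse pair has at most $E$ elements \cite[Lemma 2.2]{BHS2}.
\item If $U\trans V$ and $x\in H$, then $d_U(x,\rho^V_U)\le E$ or $d_V(x,\rho^U_V)\le E$.
\item If $U\pnest V$ and $d_U(x,y)>E$, then every geodesic from $\pi_V(x)$ to $\pi_V(y)$ passes within $E$ of $\rho^U_V$.
\item If $U\perp V$, then $d_T(\rho^U_T,\rho^V_T)\le E$ whenever both points are defined \cite[Lemma 1.5]{DHS1}.
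\item If $d_T(x,y)\le K$ for all $T$, then the distance from $x$ to $y$ is bounded in terms of $K$.
\item For every $K$ there is an $r$ such that, among any $r$ distinct domains $U$ with $d_U(x,y)\ge E$, one is properly nested in a domain $T$ with $d_T(x,y)>K$ \cite[Lemma 2.5]{BHS2}.
\item Any $o,z\in H$ are joined by a \emph{hierarchy path} $o=y_0,\ldots,y_k=z$. For all $i$ and $T$ it satisfies $d_T(y_i,y_{i+1})\le E$ and $d_T(o,y_i)+d_T(y_i,z)\le d_T(o,z)+2E$ \cite[Theorem 4.4]{BHS2}.
\item For $x,y\in H$ and a domain $U$, there is a point $x*_Uy\in H$ whose projection to $\C T$ is within $E$ of $\pi_T(x)$ if $T\nest U$, of $\pi_T(y)$ if $T\perp U$, and of $\rho^U_T$ otherwise \cite[Construction 5.10]{BHS2}.
\item The group $H$ acts on the set of domains, preserving the three relations, and acts on $\bigsqcup\C U$ by isometries $g\colon\C U\to\C(gU)$. The points $\pi_U(x)$ and $\rho^U_V$ are equivariant up to an error of $E$.
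\item For $g\in H$ of infinite order, let $\Bg(g)$ be the set of domains $U$ for which $\pi_U(\langle g\rangle)$ is unbounded. This set is nonempty and pairwise orthogonal. A positive power of $g$ fixes each $U\in\Bg(g)$ and is loxodromic on $\C U$. The numbers $d_T(1,g^n)$ are bounded uniformly over $n\in\mathbb{Z}$ and $T\notin\Bg(g)$. See \cite[Proposition 6.4 and Lemmas 6.3, 6.6, 6.7]{DHS1} and \cite[Theorem 3.1]{DHS2}.
\end{enumerate}

The \emph{level} of a domain $U$ is the largest cardinality of a nested chain with top element $U$. By (2), levels lie between $1$ and $E$. Put $C=4\cdot5^EE$, and note that $C\ge20E$.

\begin{lemma}\label{l:round}
Let $y$ lie on a hierarchy path from $o$ to $z$, and let $\ell\ge1$. There is a point $y'\in H$ such that $d_T(y,y')\le C$ for all $T$ of level at least $\ell$, and $\min\{d_T(o,y'),d_T(z,y')\}\le C$ for all $T$ of level less than $\ell$.
\end{lemma}

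\begin{proof}
Let $\kappa\ge E$. Say that a point $y$ is \emph{$\kappa$-between} if $d_T(o,y)+d_T(y,z)\le d_T(o,z)+2\kappa$ for all $T$. For such a point, call $T$ \emph{open} for $(y,\kappa)$ if $d_T(o,y)$ and $d_T(y,z)$ both exceed $4\kappa$. We claim that if $T$ is open, then
\begin{equation}\label{e:open}
d_V(y,\rho^T_V)\le3\kappa\quad\text{whenever } T\trans V\text{ or }T\pnest V.
\end{equation}
Suppose that $T\trans V$. By (3), we may assume that $d_T(y,\rho^V_T)\le E$. Then $o$ and $z$ are both more than $E$ from $\rho^V_T$ in $\C T$, so both are within $E$ of $\rho^T_V$ in $\C V$. Since $y$ is $\kappa$-between, it is within $\kappa+E$ of one of them in $\C V$, and \eqref{e:open} follows. Now suppose that $T\pnest V$. By (4), geodesics in $\C V$ from $o$ to $y$ and from $y$ to $z$ both pass within $E$ of $\rho^T_V$. Hence
\[d_V(o,z)+2d_V(y,\rho^T_V)\le d_V(o,y)+d_V(y,z)+4E\le d_V(o,z)+2\kappa+4E,\]
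which again gives \eqref{e:open}.

If $T$ and $V$ were open and transverse, then \eqref{e:open} would give $d_T(o,\rho^V_T)>E$ and $d_V(o,\rho^T_V)>E$, contrary to (3). So by (2), at most $E$ domains are open.

Suppose that some open domain $T$ has level less than $\ell$, and put $y_1=o*_Ty$. Then $d_V(o,y_1)\le E$ for $V\nest T$, and \eqref{e:open} gives $d_V(y,y_1)\le4\kappa$ for all other $V$. Therefore $y_1$ is $5\kappa$-between. Moreover, every domain that is open for $(y_1,5\kappa)$ is open for $(y,\kappa)$ and is different from $T$.

Start with the given point $y$ and with $\kappa=E$, and repeat this operation. After at most $E$ steps, no domain of level less than $\ell$ is open, and $4\kappa\le C$. The projections to domains of level at least $\ell$ have moved by at most $\sum_{i<E}4\cdot5^iE\le C$.
\end{proof}

Say that $z,z'\in H$ are \emph{$(o,K)$-compatible} if, for every domain $T$, at least one of the numbers $d_T(o,z)$, $d_T(o,z')$ and $d_T(z,z')$ is at most $K$. A coloring of a subset of $H$ is \emph{$(o,K)$-proper} if distinct $(o,K)$-compatible points receive different colors.

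\begin{lemma}\label{l:color}
For every $o\in H$ and every $K$, the set $H$ has an $(o,K)$-proper coloring with finitely many colors.
\end{lemma}

\begin{proof}
Let $Z(o,\ell,r,K)$ be the set of $z\in H$ such that $d_T(o,z)\le K$ for all $T$ of level greater than $\ell$, and for all but at most $r$ domains $T$ of level $\ell$. We prove the following assertion for all $\ell\ge1$ and $r\ge0$.
\begin{quote}
$\mathsf S(\ell,r)$: For every $K$ there is an $N$ such that, for every $o$, the set $Z(o,\ell,r,K)$ has an $(o,K)$-proper coloring with $N$ colors.
\end{quote}
Increasing $K$ enlarges both the set and the compatibility relation, so we may take $K$ to be an integer with $K\ge C$.

By (6), the cardinality of $Z(o,1,0,K)$ is bounded in terms of $K$, so $\mathsf S(1,0)$ holds. By (7), we have $Z(o,\ell+1,0,K)\subseteq Z(o,\ell,r,K)$ for some $r$ depending only on $K$. Thus $\mathsf S(\ell+1,0)$ holds once $\mathsf S(\ell,r)$ holds for all $r$. Since $Z(o,E+1,0,K)=H$, it remains to deduce $\mathsf S(\ell,r)$, for $r\ge1$, from $\mathsf S(\ell,0)$ and $\mathsf S(\ell,r-1)$.

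Fix $K$ and $o$. Let $N_0$ be the number of colors that $\mathsf S(\ell,0)$ provides for the constant $6C$, and put
\[L=2N_0K+10C.\]
Color the points that lie in $Z(o,\ell,r-1,2L)$ with a palette of their own, using $\mathsf S(\ell,r-1)$. Let $Z$ be the rest of $Z(o,\ell,r,K)$. For $z\in Z$, exactly $r$ domains $T$ of level $\ell$ have $d_T(o,z)>K$, and all of these have $d_T(o,z)>2L$.

We give each $z\in Z$ four colors in turn, each from a palette whose size does not depend on $o$. The first three force compatible points to agree on a new base point, from which one of the $r$ large projections has disappeared. Below, ``compatible'' means $(o,K)$-compatible.

\smallskip\noindent\emph{Step 1: choosing a domain.}
For $z\in Z$, let $y$ be the first point on a hierarchy path from $o$ to $z$ such that $d_T(o,y)\ge K+4C$ for some $T$ of level $\ell$. By (8), we have $d_T(o,y)\le K+5C$ for all $T$ of level at least $\ell$. Let $q(z)$ be the point $y'$ given by Lemma \ref{l:round}, so that $q(z)\in Z(o,\ell,0,K+6C)$. In each domain of level less than $\ell$, the point $q(z)$ is within $C$ of $o$ or of $z$. It follows that if $z$ and $z'$ are compatible, then $q(z)$ and $q(z')$ are $(o,K+6C)$-compatible.

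The first color of $z$ is the color of $q(z)$ provided by $\mathsf S(\ell,0)$ for the constant $K+6C$. Compatible points with the same first color then satisfy $q(z)=q(z')$.

Choose a domain $W=W(z)$ of level $\ell$ with $d_W(o,q(z))\ge K+3C$, by a rule that depends only on $q(z)$. Then $d_W(o,z)\ge K+2C-2E>K$, and hence $d_W(o,z)>2L$. Compatible points $z,z'$ with the same first color thus have the same $W$, and compatibility forces $d_W(z,z')\le K$.

The second color of $z$ is the residue of $D(z)=\lfloor d_W(o,z)\rfloor$ modulo $K+1$. Compatible points that share their first two colors have the same $W$ and the same $D$. It therefore suffices to color the set $Z'$ of points of $Z$ with given values of $W$ and $D$. Note that $D\ge2L$.

\smallskip\noindent\emph{Step 2: stopping points.}
For $z\in Z'$, choose a point $y_z$ on a hierarchy path from $o$ to $z$ with $|d_W(o,y_z)-(D-L)|\le E$. Apply Lemma \ref{l:round} to get $y_z'$, and put $p(z)=y_z'*_Wo$. From (8), (9) and the lemma we obtain:
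\begin{enumerate}[(a)]
\item $d_W(p(z),y_z)\le2C$, so that $d_W(o,p(z))\le D-L+3C$ and $d_W(p(z),z)\le L+3C$;
\item if $T\pnest W$, then $p(z)$ is within $2C$ of $o$ or of $z$ in $\C T$;
\item if $T\not\nest W$, then $p(z)$ is within $E$ of $o$ in $\C T$ when $T\perp W$, and within $E$ of $\rho^W_T$ otherwise.
\end{enumerate}
We also have the following:
\begin{enumerate}[(a)]\setcounter{enumi}{3}
\item if $T\pnest W$, and some $u,u'\in Z'$ satisfy $d_W(u,u')\le L/2$ and $d_T(u,u')>E$, then $d_T(o,p(z))\le E$ for every $z\in Z'$.
\end{enumerate}
Indeed, (4) gives $d_W(o,\rho^T_W)\ge D-L/2-E$. By (a), a geodesic in $\C W$ from $o$ to $p(z)$ stays at least $L/2-3C-E>E$ away from $\rho^T_W$. A second application of (4) proves (d).

We claim that for each $z\in Z'$ the set
\[P=\{p(u)\mid u\in Z',\ d_W(z,u)\le L/2\}\]
has at most $N_0$ elements. Consider such a point $u$. In $\C W$, the three Gromov products $(y_z|z)_o$, $(z|u)_o$ and $(u|y_u)_o$ are all at least $D-L-2E$. By (1), we get $(y_z|y_u)_o\ge D-L-4E$. Hence $d_W(y_z,y_u)\le10E$, and so $d_W(p(z),p(u))\le5C$. By (c), we have $d_T(p(z),p(u))\le2E$ for $T\not\nest W$. Thus $P\subseteq Z(p(z),\ell,0,6C)$.

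Now let $T\pnest W$. If $d_T(z,u)>E$ for some $u$ as in the definition of $P$, then by (d) all of $P$ is within $E$ of $o$ in $\C T$. Otherwise, by (b), every point of $P$ is within $3C$ of $o$ or of $z$ in $\C T$. In either case, among any three points of $P$ there are two at distance at most $6C$ in $\C T$. So any two points of $P$ are $(p(z),6C)$-compatible. The claim follows from the choice of $N_0$.

\smallskip\noindent\emph{Step 3: a common base point.}
For $0\le s\le N_0$, let
\[P_s(z)=\{p(u)\mid u\in Z',\ d_W(z,u)\le sK\}.\]
These sets are nonempty, increase with $s$, and lie in $P$. Hence $P_s(z)=P_{s+1}(z)$ for some $s<N_0$. The third color of $z$ is the least such $s$.

If $z,z'\in Z'$ are compatible and have the same third color $s$, then $d_W(z,z')\le K$ gives $P_s(z)\subseteq P_{s+1}(z')=P_s(z')$. By symmetry, $P_s(z)=P_s(z')$. Choose a point $o'(z)\in P_s(z)$ by a rule that depends only on this set. Then $o'(z)=o'(z')$.

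\smallskip\noindent\emph{Step 4: the induction.}
Let $z\in Z'$ and $o'=o'(z)$. By (a), we have $d_W(o',z)\le L+3C+L/2\le2L$. We also have
\begin{equation}\label{e:closer}
d_T(o',z)\le d_T(o,z)+2E\quad\text{for all }T\not\nest W.
\end{equation}
For $T\perp W$ this is (c). For the other cases, recall that $d_W(o,z)>2E$. If $T\trans W$, then (3) places $\rho^W_T$ within $E$ of $o$ or of $z$. If $W\pnest T$, then (4) places it within $E$ of a geodesic between them. Now (c) gives \eqref{e:closer}. It follows that $z\in Z(o',\ell,r-1,2L)$.

Next, let $z,z'\in Z'$ be compatible, with $o'(z)=o'(z')=o'$. We check that they are $(o',2L)$-compatible. Let $T$ be a domain with $d_T(z,z')>K$. Then $T\ne W$, and we may assume that $d_T(o,z)\le K$. If $T\not\nest W$, then $d_T(o',z)\le K+2E$ by \eqref{e:closer}. If $T\pnest W$, then (d) applied to $z,z'$ gives $d_T(o,o')\le E$, so $d_T(o',z)\le K+E$. Both bounds are at most $2L$.

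The fourth color of $z$ is its color in an $(o',2L)$-proper coloring of $Z(o',\ell,r-1,2L)$, provided by $\mathsf S(\ell,r-1)$. Distinct compatible points that share their first three colors differ in the fourth. This proves $\mathsf S(\ell,r)$.
\end{proof}

The \emph{orthogonality graph} $\Omega$ has a vertex for each domain $U$ with $\pi_U(H)$ unbounded, and an edge for each orthogonal pair.

\begin{thm}\label{t:orth}
The orthogonality graph of every HHG has finite chromatic number.
\end{thm}

\begin{proof}
For each vertex $U$ of $\Omega$, choose $x\in H$ with $d_U(1,x)>3E$, and put $z_U=x*_U1$. Suppose that $U\perp V$. Then $d_U(1,z_U)>2E$ and $d_U(1,z_V)\le E$, so $z_U\ne z_V$.

Let $T$ be any domain. If $T\perp U$ then $d_T(1,z_U)\le E$, and likewise for $V$. If $T$ is orthogonal to neither, then it is nested in neither, and (5) and (9) give $d_T(z_U,z_V)\le3E$. Thus $z_U$ and $z_V$ are $(1,3E)$-compatible. We may now give $U$ the color of $z_U$ from Lemma \ref{l:color}.
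\end{proof}

The next lemma takes the place of the clique graph embedding in \cite{KK}. It uses no decomposition of elements into commuting pieces.

\begin{lemma}\label{l:big}
Suppose that $A(\gam)$ is a subgroup of $H$.
\begin{enumerate}[\upshape(i)]
\item If $u$ and $v$ are adjacent vertices of $\gam$, then $\Bg(u)\cup\Bg(v)$ is a clique of $\Omega$.
\item A connected subgraph of $\gam$ on whose vertices $\Bg$ is constant has at most $E$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $u$ and $v$ commute, each permutes both of the finite sets $\Bg(u)$ and $\Bg(v)$. After passing to powers, both fix every member of these sets. Suppose that $U\in\Bg(u)$ and $V\in\Bg(v)$ are distinct and not orthogonal. By symmetry we may assume that $\rho^V_U$ is defined. By (10), its $\langle u\rangle$-orbit in $\C U$ is bounded, which contradicts (11).

(ii) Let $B=\{U_1,\ldots,U_k\}$ be the common value, so that $k\le E$. Suppose that the subgraph contains distinct vertices $v_0,\ldots,v_k$. Replace its vertices by powers that fix each $U_i$ and are loxodromic on $\C U_i$. Commuting loxodromics have the same two limit points. By connectedness, $v_0,\ldots,v_k$ all fix the same two points of $\partial\C U_i$. So the orbit of $\pi_{U_i}(1)$ under $\langle v_0,\ldots,v_k\rangle$ lies in a bounded neighborhood of a quasigeodesic line.

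Consider the elements $g=v_0^{n_0}\cdots v_k^{n_k}$ with $0\le n_j\le n$. They are distinct in the abelianization of $A(\gam)$, so there are $(n+1)^{k+1}$ of them. Their projections to $\C U_i$ lie within $O(n)$ of $\pi_{U_i}(1)$ and near the quasigeodesic, so they are covered by $O(n)$ balls of bounded radius. Each $v_j$ preserves $B$. Hence (10), (11) and the triangle inequality bound $d_T(1,g)$ independently of $n$ and of $T\notin B$.

The elements $g$ therefore fall into $O(n^k)$ classes, within each of which all projections have bounded diameter. By (6), these classes have bounded cardinality. This gives $(n+1)^{k+1}=O(n^k)$, which is absurd.
\end{proof}

We will need Erd\H{o}s' theorem on girth and chromatic number in its original, quantitative form.

\begin{thm}[Erd\H{o}s \cite{Erd}]\label{t:erdos}
For every $M$ there is an $\epsilon>0$ such that, for arbitrarily large $n$, some graph with $n$ vertices has girth at least $M$ and chromatic number at least $n^\epsilon$.
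\end{thm}

\begin{proof}[Proof of Theorem \ref{t:hhg}]
Let $f$ be a proper coloring of $\Omega$ with $m$ colors, as given by Theorem \ref{t:orth}. Suppose that $A(\gam)<H$, and assign to each vertex $v$ the set $f(\Bg(v))$. If $u$ and $v$ are adjacent, then $f$ is injective on $\Bg(u)\cup\Bg(v)$ by Lemma \ref{l:big}(i). So $u$ and $v$ are assigned the same set only if $\Bg(u)=\Bg(v)$. By Lemma \ref{l:big}(ii), the edges with this property span a graph whose components have at most $E$ vertices. Hence $\chi(\gam)\le2^mE$. The second assertion follows from Theorem \ref{t:erdos}.
\end{proof}

\section{The proof of Theorem \ref{t:cube}}\label{s:cube}
The \emph{crossing graph} of a CAT(0) cube complex has a vertex for each hyperplane and an edge for each crossing pair. For a square complex it is triangle-free. The \emph{degree} of a complex is the supremum of its vertex degrees. We begin with the following result.

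\begin{thm}[Davies--Petyt \cite{DP}, Theorem A]\label{t:dp}
There are finite CAT(0) square complexes of degree at most five whose crossing graphs have arbitrarily large chromatic number.
\end{thm}

In \cite{DP} this is stated for one infinite complex, which embeds isometrically in no finite product of trees. As recalled there, this means that its crossing graph has infinite chromatic number. The form above follows from the de Bruijn--Erd\H{o}s theorem, by taking convex hulls of finite sets.

Our task is to fit all of these complexes into one compact complex. A square complex is \emph{nonpositively curved} if no vertex link has a cycle of length less than four, counting loops and double edges as cycles. A combinatorial map between such complexes is a \emph{local isometry} if it embeds each link as an induced subgraph. Local isometries are injective on fundamental groups \cite[Proposition II.4.14]{BH}.

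Let $Q$ be a finite CAT(0) square complex with base vertex $o$, and orient its edges away from $o$. We use the following standard facts. Parallel edges are oriented alike, so every square has a source and a sink. A vertex has at most two incoming edges, and if it has two then it is the sink of exactly one square. Each hyperplane has a unique dual edge closest to $o$, which we call \emph{initial}. An edge is initial exactly when it is the only incoming edge at its terminal vertex. The carrier of a hyperplane is a convex subcomplex of the form $[0,1]\times T$, where $T$ is a tree.

Fix a prime $p\ge5$. A \emph{weighting} is a function $\lambda$ from the edges to $\F_p$ that satisfies
\begin{equation}\label{e:rule}
\lambda(a')=\lambda(a)+2\lambda(b),\qquad\lambda(b')=\lambda(b)+2\lambda(a)
\end{equation}
on every square. Here $a,b$ are the sides leaving the source, and $a',b'$ are the sides parallel to $a,b$ respectively. Since $3\ne0$ in $\F_p$, the weights of any two adjacent sides determine all four.

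By induction on the distance from $o$, any assignment of weights to the initial edges extends uniquely and linearly to a weighting. The same induction shows that $\lambda(e)$ depends only on the initial edges of the hyperplanes separating $o$ from the terminal vertex of $e$.

Number the hyperplanes $h_1,\ldots,h_n$ of $Q$ in order of the distance from $o$ to their carriers. Thus $i<j$ whenever $h_i$ separates $o$ from the carrier of $h_j$. Let $Q'$ be the CAT(0) square complex obtained by cutting each edge dual to $h_j$ into $2^j$ edges, and each square into the corresponding grid. For a square $s$ of $Q$, let $\hat s$ be the square of this grid at the sink of $s$. Given a weighting of $Q'$, let $\sigma(s)$ be the sum of the weights of the two sides leaving the source of $\hat s$.

\begin{lemma}\label{l:control}
Every function from the squares of $Q$ to $\F_p$ is equal to $\sigma$ for some weighting of $Q'$.
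\end{lemma}

\begin{proof}
The initial edges of $Q'$ are the pieces of the initial edges of $Q$. Call the $2^j$ pieces that come from $h_j$ the \emph{$j$th block}. Say that a square $s$ of $Q$ has \emph{index} $j$ if it is dual to $h_i$ and $h_j$ with $i<j$.

Let $s$ be such a square. Any third hyperplane separating $o$ from the sink of $s$ fails to cross one of $h_i$ and $h_j$. It then separates $o$ from the carrier of that hyperplane, so its number is less than $j$. Hence $\sigma(s)$ depends only on the first $j$ blocks. We may therefore choose the weights one block at a time. It suffices to show that the numbers $\sigma(s)$, for $s$ of index $j$, are linearly independent functions of the weights on the $j$th block, when all other initial weights are zero.

Write the carrier of $h_j$ as $[0,1]\times T$, with $\{0\}\times T$ on the side of $o$, and root $T$ at the initial edge. A square $s$ of index $j$ has the form $[0,1]\times f$. Let $d(s)$ be the length, measured in $Q'$, of the path in $T$ that starts at the root and ends with $f$. This is the sum of $2^k$ over the hyperplanes $h_k$ crossed by the path. These hyperplanes separate $o$ from the sink of $s$, so each has $k<j$. Different paths from the root cross different sets of hyperplanes. Thus the numbers $d(s)$ are distinct, and they lie between $1$ and $w-1$, where $w=2^j$.

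The product of $[0,1]$ with the path is a $w\times d(s)$ grid in $Q'$. Let $a_{x,y}$ and $b_{x,y}$ be the weights of the horizontal and vertical edges leaving its vertex $(x,y)$. The $a_{x,0}$ are the weights on the $j$th block. We have $b_{0,y}=0$, since these edges lie on the same side of $h_j$ as $o$. In the ring $R=\F_p[t]/(t^w)$, put $A_y=\sum_{x<w}a_{x,y}t^x$ and $B_y=\sum_{x<w}b_{x,y}t^x$. Then \eqref{e:rule} gives
\[B_y=\frac{2t}{1-t}A_y,\qquad A_{y+1}=\varphi A_y,\qquad\text{where }\ \varphi=1+\frac{4t}{1-t}.\]
Hence $\sigma(s)$ is the coefficient of $t^{w-1}$ in
\[A_{d(s)-1}+B_{d(s)-1}=\frac{1+t}{1-t}\,\varphi^{d(s)-1}A_0.\]
Since $\varphi-1$ is $t$ times a unit, the elements $1,\varphi,\ldots,\varphi^{w-1}$ form a basis of $R$. The factor $(1+t)/(1-t)$ is a unit, and the coefficient of $t^{w-1}$ in a product is a nondegenerate pairing on $R$. The required independence follows.
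\end{proof}

\begin{lemma}\label{l:universal}
For every $\Delta$ there is a compact, connected, nonpositively curved square complex $X$ with the following property. For every finite CAT(0) square complex $Q$ of degree at most $\Delta$, there is a local isometry $Q'\to X$.
\end{lemma}

\begin{proof}
Color the vertices of each such $Q$, from one finite palette depending only on $\Delta$, so that distinct vertices at distance at most four have different colors. The \emph{star} of a vertex $u$ is the union of the closed cells containing $u$. The \emph{type} of $u$ is its star, with each vertex renamed by its color and with the center distinguished. The \emph{type} of a square is the set of types of its four vertices. There are finitely many types. Choose $p$ large enough that we can encode the types of squares by distinct elements of $\F_p$. By Lemma \ref{l:control}, each $Q'$ has a weighting for which $\sigma(s)$ is the code of the type of $s$, for all squares $s$ of $Q$.

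Call an edge of $Q'$ \emph{marked} if it is parallel to the last piece of an edge of $Q$, and \emph{blank} otherwise. Collapsing the blank edges gives a map $Q'\to Q$, so every vertex of $Q'$ \emph{lies over} a vertex of $Q$. Let $e$ be an edge of $Q'$ parallel to a piece of an edge dual to the hyperplane $h$ of $Q$, and let $x$ be an endpoint of $e$ lying over $u$. Exactly one edge of $Q$ at $u$ is dual to $h$. We call it the \emph{port} of $e$ at $x$, and record it by the colors of its endpoints.

We label the cells of $Q'$ as follows. The label of a vertex is the type of the vertex below it. The label of an oriented edge records its weight, whether it is marked, the labels of its two endpoints, and its ports at both ends. The label of a square records the edge labels along its two directed paths from source to sink. These two paths begin with different ports, so no label of a square has a symmetry.

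Let $X$ be obtained from the disjoint union of all the complexes $Q'$ by identifying cells with equal labels. There are finitely many labels, so $X$ is compact.

We check that $X$ is nonpositively curved. A vertex of $X$ is a type $\tau$, and each edge-end at this vertex has a port, which is an edge at the center of $\tau$. Consider a corner of a small square of $Q'$ contained in a square $s$ of $Q$. The ports of its two sides are the two sides of $s$ at the vertex below. So taking ports defines a graph homomorphism from the link of $\tau$ in $X$ to the link of the center of $\tau$. The latter has no loops or triangles, and hence neither has the former.

To exclude double edges, we show that the two edge-ends at a corner determine the label of the small square and the position of the corner in it. Their orientations give the position. Their labels determine which of the four sides are marked and, by \eqref{e:rule}, all four weights. The type $\tau$ and the two ports determine the colors of the four vertices of $s$. Moving along a blank side does not change the vertex below, while moving along a marked side moves it along the port. So we know the color below each of the four corners, and all of the ports.

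The two edge labels also contain the labels of three of the four vertices. If one of the two sides is blank, then the fourth vertex lies over the same vertex as one of these three. If both are marked, then the small square is $\hat s$. In that case the weights give $\sigma(s)$, and hence the types of all four vertices of $s$. The fourth label is the one whose center has the appropriate color. Thus $X$ is nonpositively curved.

Finally, we check that $Q'\to X$ is a local isometry at a vertex $x$. Two edges at $x$ with the same port run in the $[0,1]$ direction of one carrier, so one is incoming and the other is outgoing. The map on links is therefore injective. Suppose that two edges at $x$ become adjacent in the link in $X$. Then their ports span a square $s$ of $Q$, dual to hyperplanes $h$ and $h'$, and $x$ lies in the carriers of both. These carriers intersect exactly in $s$, because no third hyperplane crosses both $h$ and $h'$. So the two edges are perpendicular edges of the grid in $s$, and they span a square of $Q'$.

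If $X$ is disconnected, join its components by new edges that lie in no square. This preserves all the other properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cube}]
For a nonpositively curved square complex $Y$, define $Y^{(2)}$ as follows. Replace each edge $e$ by two edges $e^+$ and $e^-$ with the same endpoints. Replace each square by four squares, one for each way of giving a sign to each of its two pairs of opposite sides. The effect on a link is to replace each vertex by two nonadjacent copies and each edge by a four-cycle. Hence $Y^{(2)}$ is nonpositively curved, and a local isometry $Y\to Y_1$ induces a local isometry $Y^{(2)}\to Y_1^{(2)}$.

If $Y$ is finite and CAT(0), then $\pi_1Y^{(2)}$ is the right-angled Artin group on the crossing graph of $Y$. To see this, orient the edges away from a base vertex and collapse the copy of $Y$ formed by the positive cells, which is contractible. The negative edges become generators. The squares with mixed signs identify parallel generators, and the squares with two negative signs make the generators of crossing hyperplanes commute.

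Let $X$ be given by Lemma \ref{l:universal} with $\Delta=5$, and put $G=\pi_1X^{(2)}$. Let $Q$ be one of the complexes in Theorem \ref{t:dp}, with crossing graph $\gam$. Then $\gam$ is triangle-free, and it is an induced subgraph of the crossing graph $\gam'$ of $Q'$. Hence
\[A(\gam)\le A(\gam')\cong\pi_1(Q')^{(2)}\le G,\]
and $\chi(\gam)$ can be made arbitrarily large.

A finite index subgroup of $G$ contains the $m$th powers of the generators of $A(\gam)$ for some $m\ge1$, and these generate another copy of $A(\gam)$. By Theorem \ref{t:hhg}, such a subgroup does not embed in any HHG.
\end{proof}

\section{The proof of Theorem \ref{t:log}}
Here we repeat the argument for Theorem \ref{t:hhg}, with hyperplanes in place of domains. The following estimate is the substitute for Theorem \ref{t:orth}.

\begin{lemma}\label{l:log}
Fix $d$ and $\Delta$. In a CAT(0) cube complex of dimension at most $d$ and degree at most $\Delta$, any $n\ge2$ hyperplanes span a subgraph of the crossing graph with chromatic number $O((\log n)^{d-1})$.
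\end{lemma}

\begin{proof}
Let $f_d(n)$ be the largest chromatic number that occurs for at most $n$ hyperplanes, so that $f_1(n)\le1$. Choose a vertex in the carrier of each of the given hyperplanes, and let $x$ be a vertex minimizing the sum of the distances to these. Let $k$ be one of the at most $\Delta$ hyperplanes dual to an edge at $x$. By minimality, $k$ separates $x$ from at most $n/2$ of the chosen vertices.

The given hyperplanes that cross $k$ define hyperplanes of the cube complex $k$, with the same crossings. So those that equal or cross $k$ can be colored with $1+f_{d-1}(n)$ colors. Do this for each $k$, with separate palettes.

Every remaining hyperplane is separated from $x$ by some such $k$, and so is every remaining hyperplane that crosses it. Hence the components of the remaining graph have at most $n/2$ vertices. This gives
\[f_d(n)\le\Delta(1+f_{d-1}(n))+f_d(\lfloor n/2\rfloor),\]
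and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:log}]
Subdivide the cube complex once. It still has bounded degree, and so has finite dimension $d$. Every infinite order element $v\in G$ now translates along a combinatorial geodesic line \cite{Hgl}. Let $W(v)$ be the set of hyperplanes crossed by this axis. It is a finite union of $\langle v\rangle$-orbits. A hyperplane belongs to $W(v)$ exactly when some power of $v$ maps one of its halfspaces properly into itself \cite[\S2]{CS}. In particular, the centralizer of $v$ preserves $W(v)$. Moreover, every orbit of a nontrivial power of $v$ meets both sides of every hyperplane in $W(v)$.

Suppose that $A(\gam)<G$, that $u$ and $v$ are adjacent vertices, and that $h\in W(v)\setminus W(u)$. Since $u$ permutes the finitely many $\langle v\rangle$-orbits in $W(v)$, some element $u^av^{-b}$ with $a>0$ preserves both halfspaces of $h$. If $b\ne0$, this would put $h$ in $W(u)$. So $u^a$ stabilizes $h$. The carrier of $h$ then contains an orbit of $u^a$, and therefore $h$ crosses every member of $W(u)$.

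Define the \emph{factors} of $v$ to be the components of the graph on $W(v)$ in which two hyperplanes are adjacent when they do not cross. There are at most $d$ factors. If $u$ and $v$ are adjacent, then by the previous paragraph each factor of $v$ either is a factor of $u$, or consists of hyperplanes that cross every member of $W(u)$. Choose one hyperplane from each set that occurs as a factor, and let $B(v)$ consist of those chosen from the factors of $v$. For adjacent $u$ and $v$, the set $B(u)\cup B(v)$ is a clique of the crossing graph, and $B(u)=B(v)$ only if $W(u)=W(v)$.

We claim that at most $d$ vertices of $\gam$ have the same set $W=W(v)$. Suppose that $v_0,\ldots,v_d$ do. Fix a vertex $x$ of the complex, and consider the $(m+1)^{d+1}$ elements $g=v_0^{m_0}\cdots v_d^{m_d}$ with $0\le m_j\le m$. The number of hyperplanes outside $W$ that separate $x$ from $v_j^{m_j}x$ is at most twice the distance from $x$ to the axis of $v_j$. Each $v_j$ preserves $W$, so the number of hyperplanes outside $W$ that separate $x$ from $gx$ is bounded independently of $m$.

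By Dilworth's theorem, $W$ is a union of $d$ nested chains. Since $gx$ is within $O(m)$ of $x$, there are $O(m^d)$ possibilities for the set of hyperplanes in $W$ that separate them. Two elements $g$ with the same set move $x$ to points a bounded distance apart. By properness, each possibility therefore occurs boundedly often. This gives $(m+1)^{d+1}=O(m^d)$, a contradiction which proves the claim.

If $\gam$ has $n$ vertices, then the sets $B(v)$ contain at most $dn$ hyperplanes in all. By Lemma \ref{l:log}, these have a proper coloring $f$ with $N=O((\log n)^{d-1})$ colors. There are at most $(N+1)^d$ possible sets $f(B(v))$, and adjacent vertices $u,v$ share this set only if $W(u)=W(v)$. By the claim, $\chi(\gam)\le d(N+1)^d$. The last assertion of the theorem follows from Theorem \ref{t:erdos}, since $n^\epsilon$ eventually exceeds $c(\log n)^c$.
\end{proof}

\end{document}
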